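\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\V}{\mathcal V}
\newcommand{\mm}{\mathfrak m}
\newcommand{\bn}{\mathbf n}
\newcommand{\bi}{\mathbf i}
\newcommand{\tW}{\widetilde W}
\DeclareMathOperator{\sech}{sech}

\begin{document}

\title[Rough maximal operators below $L\log L$]{Endpoint estimates for rough maximal operators below $L\log L$ in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $d\ge3$ and $\alpha>1-1/((d-1)^2+1)$. We prove that for every $\Omega\in L(\log L)^\alpha(\mathbb S^{d-1})$ the rough maximal operator $M_\Omega$ is of weak type $L\log\log L$. It is of weak type $(1,1)$ if $\Omega$ also has a doubly logarithmic $L^1$ modulus of continuity. Thus, up to a double logarithm, the $L\log L$ hypothesis of Christ and Rubio de Francia can be weakened by a power of the logarithm in every dimension.
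\end{abstract}

\maketitle

\section{Introduction and statement of the main result}

Let $\Omega$ be homogeneous of degree zero on $\R^d$ and integrable on $\mathbb S^{d-1}$. The rough maximal operator is
\[
M_\Omega f(x)=\sup_{r>0}r^{-d}\int_{|y|<r}|\Omega(y)f(x-y)|\,dy .
\]
The method of rotations of Calder\'on and Zygmund \cite{CZ} bounds it on $L^p$ for $p>1$, and locally from $L\log L$ to $L^1$. In 1978, R.~Fefferman \cite{Fe} proved weak type $(1,1)$ under an $L^1$-Dini condition. In 1988, after the planar work of Christ \cite{Ch}, Christ and Rubio de Francia \cite{CR} proved it for $\Omega\in L\log L$. This is also the hypothesis in Seeger's theorem on singular integrals \cite{Se}, in Lai's theorem on their maximal truncations \cite{Lai}, and in the criterion of Lai and Xu \cite{LX}, whose proof starts from the bound for $M_\Omega$.

Stein \cite[p.~83]{St} asked whether $\Omega\in L^1$ suffices. Chen, Ji and Wang \cite{CJW} recently showed that it does not; see \cite{LM,ZJ} for further counterexamples. They also proved that $L(\log L)^{1/2}$ suffices in the plane. For $d\ge3$ there is a sufficient condition in terms of Hausdorff content \cite{CJ}, but we know of no published result that lowers the power of the logarithm. Set
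\[
\alpha_d=\frac{(d-1)^2}{(d-1)^2+1}.
\]

\begin{theorem}\label{main}
Let $d\ge3$, $\alpha_d<\alpha<1$ and $\Omega\in L(\log L)^\alpha(\mathbb S^{d-1})$.
\begin{enumerate}
\item[(i)] For every $\beta>1-\alpha$ there is $C$ such that, for all $f$ and $\lambda>0$,
\[
|\{M_\Omega f>\lambda\}|\le C\int_{\R^d}\frac{|f|}{\lambda}\Big(\log\log\Big(e^e+\frac{|f|}{\lambda}\Big)\Big)^{\beta}.
\]
\item[(ii)] Suppose in addition that, for some $\gamma>1$,
\[
\int_{1<|y|<2}|\Omega(y+u)-\Omega(y)|\,dy=O\big((\log\log(1/|u|))^{-\gamma}\big),\qquad u\to0 .
\]
Then $M_\Omega$ is of weak type $(1,1)$.
\end{enumerate}
\end{theorem}

Part (i) assumes no regularity of $\Omega$. By density it implies that the $\Omega$-averages of every function locally in $L\log\log L$ converge almost everywhere. The theorem is not a complete answer. We have not removed the double logarithm from $f$ and from $\Omega$ at the same time, we do not expect $\alpha_d$ to be optimal, and we do not treat singular integrals.

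The proof has two parts. If the kernel is smoothed at angular scale $\delta$, the weak norm is $O((\log1/\delta)^{1-1/d})$ (Lemma~\ref{coarse}). The main work is to show that the finer structure of $\Omega$ hardly contributes (Lemma~\ref{fine}).

Both parts use Alesker's quaternionic Monge--Amp\`ere operator \cite{Al} as a substitute for the polynomial method of \cite{Dv,GK,Ar}. In particular, Lemma~\ref{nik} contains the critical $L^d$ bound for the Nikodym maximal function, and so has the strength of the Kakeya conjecture. For that problem see \cite{Co} when $d=2$, \cite{WZ,OAI} when $d=3$, and also \cite{Mix}. Lemmas~\ref{nik} and \ref{coarse} are only tools here and we claim no priority for them, but they are proved in full. A selection of rays was used in the plane in \cite{CJW}, and partitions of directions with small crossing number in \cite{DP}.

Section~\ref{red} reduces the theorem to Lemmas~\ref{nik} and \ref{fine}. Section~\ref{sfine} derives Lemma~\ref{fine} from an estimate for nearly coplanar lines and an estimate for transversal lines. The former is proved in Section~\ref{sflat}. The latter and Lemma~\ref{nik} are proved in Section~\ref{spot}, which uses nothing proved before it. Appendix~\ref{app} states the results we quote.

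We use the following notation.
\begin{itemize}
\item Points are $z=(t,x)\in\R\times\R^{d-1}$, and $t$ is called time.
\item $\V=[-1,1)^{d-1}$ and $e_v=(1,v)$. A line $\ell$ of slope $v$ has direction $e_v$, and $\ell(t)$ is its point at time $t$.
\item $p=d/(d-1)$ and $q=1+1/d$, so $1<q<p$.
\item $b_r$ is the normalized indicator of $\{|z|<r\}$, and $\rho_r(z)=r^{-d}(1+|z|/r)^{-d-1}$.
\item Constants depend only on $d$, unless indicated otherwise.
\end{itemize}

\section{Proof of Theorem \ref{main}: reductions}\label{red}

\subsection{Reduction to a regularized dyadic operator}
Split $\R^d$ into the cones over the faces of a cube. By symmetry it suffices to bound $\sup_jK_j^\omega*f$ for $f\ge0$, where $\omega(v)=|\Omega(e_v)|$ and
\[
K_j^\omega*f(z)=2^{-j}\int_{2^j}^{2^{j+1}}\int_{\V}f(z-se_v)\omega(v)\,dv\,ds .
\]
We often omit the superscript.

\begin{proposition}\label{quant}
Let $N,L\ge3$ be integers, $0\le\omega\le2^N$, $\int\omega\le1$ and $h=2^{-L}$. Then
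\[
\Big\|\sup_jK_j*b_{h2^j}*f\Big\|_{1,\infty}\lesssim(N^{\alpha_d}+\log L)\|f\|_1 .
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}]
Here constants may depend on $\Omega,\alpha,\beta,\gamma$. Take $\lambda=1$ and put $L_k=2^{2^k}$, $L_{-1}=0$. Let $\omega_i$ be the restriction of $\omega$ to $\{2^{2^{i-1}}<\omega\le2^{2^i}\}$, or to $\{\omega\le2\}$ if $i=0$. A constant multiple of $2^{i\alpha}\omega_i$ satisfies the hypotheses of the proposition with $N\approx2^i$.

(i) The part of $f$ where $f\le1$ contributes a bounded function. Let $f_k$ be the part where $2^{L_{k-1}}<f\le2^{L_k}$. For $k>i$ apply Lemma~\ref{CRlem} to $(\omega_i,f_k)$. For $k\le i$ apply the proposition with $L=10(2^i+L_k)$. Since $|\widehat{K_0^\omega}(\xi)|\lesssim\|\omega\|_\infty|\xi|^{-1/2}$, Plancherel's theorem bounds the error of regularization by
\[
\sum_j\|K_j^{\omega_i}*(f_k-b_{h2^j}*f_k)\|_2^2\lesssim h\|\omega_i\|_\infty^2\|f_k\|_2^2\le4^{-i-k}\|f_k\|_1 .
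\]
These errors are summable in $L^2$. Choose $\alpha'\in(\alpha_d,\alpha)$ with $1-\alpha'<\beta$. In both cases the main term has weak norm $\lesssim2^{-i\alpha}2^{i\alpha'}2^{k(1-\alpha')}\|f_k\|_1$. By Lemma~\ref{SW}, their sum has weak norm $\lesssim\sum_k2^{k\beta}\|f_k\|_1$. This proves (i).

(ii) Let $\omega^k$ be the average of $\omega$ on dyadic cubes of side $h_k=2^{-L_{k+1}}$, and $\omega^{-1}=0$. The functions $|\omega^k-\omega^{k-1}|$ are bounded in $L(\log L)^\alpha$, and have integral $O(2^{-k\gamma})$ by hypothesis. Split each into levels as above. The piece $(i,k)$ has integral $\lesssim a_{ik}=\min(2^{-i\alpha},2^{-k\gamma})$. It is constant on cubes of side $h_k$, so its kernels satisfy $K_j\lesssim K_j*b_{h_k2^j}$. By the proposition its operator has weak norm $\lesssim a_{ik}((2^i+k)^{\alpha_d}+2^k)$. This decays geometrically in $i+k$, and Lemma~\ref{SW} applies.
\end{proof}

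\subsection{Calder\'on--Zygmund decomposition}
From now on $\omega$ is as in Proposition~\ref{quant}. We may assume that $f$ has compact support and that $j$ ranges over a finite interval. Take the Calder\'on--Zygmund cubes $Q$ of $f$ at height one. Given $\varepsilon<1/4$, let $f_j^\varepsilon$ be the restriction of $f$ to the cubes with side in $(\varepsilon2^j,2^{j-2})$. The smaller cubes and the good part contribute $O(1)$ after convolution with $b_{\varepsilon2^j}$. A larger cube contributes only inside $CQ$. Hence, outside a set of measure $O(\|f\|_1)$,
\begin{equation}\label{cz}
K_j*b_{\varepsilon2^j}*f\le C+K_j*b_{\varepsilon2^j}*f_j^\varepsilon\quad\text{for all }j .
\end{equation}

\subsection{The coarse operator}

\begin{lemma}\label{nik}
Let $A\ge1$ and $0<h\le1/2$. Let $E\subset\{|t-t_0|\le A\}$ be a finite union of cubes from a grid of side $h$. Then
\[
\int_{\R^{d-1}}\Big(\sup_{|v|\le A}\int\frac{\chi_E(t,x+(t-t_0)v)}{|t-t_0|+h}\,dt\Big)^ddx\lesssim_A\Big(\log\frac1h\Big)^{d-1}\int_E\frac{dz}{|t-t_0|+h}.
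\]
\end{lemma}

The proof is in Section~\ref{spot}.

\begin{lemma}\label{coarse}
For dyadic $\delta<1/4$,
\[
\Big\|\sup_jK_j*\rho_{\delta2^j}*f\Big\|_{1,\infty}\lesssim(\log1/\delta)^{1-1/d}\|f\|_1 .
\]
\end{lemma}

\begin{proof}
We have $\rho_\delta\lesssim\sum_{i\ge0}2^{-i}b_{2^i\delta}$, and the terms with $2^i\delta\ge1/4$ are controlled by the Hardy--Littlewood operator. By Lemma~\ref{SW} we may therefore replace $\rho$ by $b$. Put $\Lambda=\log_2(1/\delta)$ and group the indices $j$ into blocks of length $\Lambda$. In \eqref{cz} with $\varepsilon=\delta$, each cube occurs in at most two blocks. So it suffices to treat one block.

Write the set where the maximal function exceeds one as a disjoint union $E=\bigcup E_j$, with $K_j*b_{\delta2^j}*f>1$ on $E_j$. Put $g_j=\rho_{\delta2^j}*\chi_{E_j}$ and
\[
\mathcal N(z)=\sup_{v\in\V}\sum_j2^{-j}\int_{2^{j-1}}^{2^{j+1}}g_j(z+se_v)\,ds .
\]
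Fix $t_0$. The function $g=\sum_jg_j\chi_{[2^{j-1},2^{j+1})}(t-t_0)$ is bounded. It is comparable to a constant on each cube of a grid of side $\delta\min2^j$ with a vertex at time $t_0$. Apply Lemma~\ref{nik} to the level sets of the corresponding step function. The Minkowski and Jensen inequalities give
\[
\int\mathcal N(t_0,x)^d\,dx\lesssim\Lambda^{d-1}\int\frac{g(z)}{|t-t_0|}\,dz .
\]
Integration in $t_0$ yields $\|\mathcal N\|_d^d\lesssim\Lambda^{d-1}|E|$. Thus, with $\lambda=C\Lambda^{1-1/d}$, the sets $E_j'=E_j\cap\{\mathcal N\le\lambda\}$ fill at least half of $E$.

Put $g_j'=b_{\delta2^j}*\chi_{E_j'}$. For all $y,v$ we claim that
\[
\sum_j2^{-j}\int_{2^j}^{2^{j+1}}g_j'(y+se_v)\,ds\lesssim\lambda .
\]
Let $i$ be the first index with a nonzero term. Some $z\in E_i'$ lies within $\delta2^i$ of $y+s_0e_v$, where $0\le s_0\le2^{i+1}$. For $j\ge i+2$ we have $g_j'(y+se_v)\lesssim g_j(z+(s-s_0)e_v)$. So the sum is at most $2+C\mathcal N(z)$. Integrating the claim against $f(y)\omega(v)$ gives $|E|\lesssim\lambda\|f\|_1$.
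\end{proof}

\subsection{Removal of rays}
We identify a pair $(y,v)$ with the line through $y$ of slope $v$, and call $y$ its source. Put $I=[1/2,4)$. For a measure $\nu$ on such pairs, let
\[
\mm=\mm[\nu]=\int\!\!\int_I\delta_{\ell(t)}\,dt\,d\nu(\ell),
\]
and let $m_w$ be the average of $\mm$ on dyadic cubes of side $w$, called $w$-cubes.

\begin{lemma}\label{fine}
There is $C_0$ with the following property. Let $J$ be an integer with $C_0\log L\le J\le N$. Then there is a dyadic $\delta=\delta(d,N,J)\le2^{-N}$, with $\log(1/\delta)\lesssim J(N/J)^{d-1}$, such that the following holds if $h=2^{-L}\le\delta$.

Let $\sigma$ be a measure on $[0,1/4]^d$ of mass $F\le1$. Let $d\nu=\omega_y(v)\,dv\,d\sigma(y)$, where $0\le\omega_y\le2^N$ on $\V$ and $\int\omega_y\le1$. Assume that
\begin{equation}\label{KT}
\nu\{(y,v):y+[0,2^{-J}]e_v\subset U\}\le|U|
\end{equation}
for every finite union $U$ of $h$-cubes. Then
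\[
|\{z:1\le t<3,\ m_h(z)>C\rho_\delta*\mm(z)+1\}|\lesssim F/L .
\]
\end{lemma}

\begin{proof}[Proof of Proposition \ref{quant}]
Put $J=\lceil N^{\alpha_d}+C_0\log L\rceil$, and replace $N$ by $J$ if $J>N$. The choice of $\alpha_d$ gives $\log(1/\delta)\lesssim J^{d/(d-1)}$, so the constant in Lemma~\ref{coarse} is $O(J)$. That lemma settles the case $h>\delta$. Assume $h\le\delta$.

Start with the measure $f(y)\omega(v)\,dy\,dv$ and go through the indices $j$ in decreasing order. At step $j$ choose a finite union $U_j$ of $h2^j$-cubes maximizing
\[
\big(\text{mass of the remaining pairs with }y+[0,2^{j-J}]e_v\subset U\big)-|U|,
\]
and remove those pairs. Comparison with the empty set gives $\sum|U_j|\le\|f\|_1$. Comparison with $U_j\cup U$ shows that the pairs remaining after step $j$ satisfy \eqref{KT}, rescaled by $2^j$.

Use \eqref{cz} with $\varepsilon=h$. A pair removed at step $j$ contributes to the indices $i<j-J$ only inside the triples of the cubes of $U_j$. The contributions to the indices $j-J\le i\le j$ have total $L^1$ norm at most $(J+1)\|f\|_1$.

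At index $j$ we are left with the pairs that survive step $j$ and have source in the cubes of $f_j^h$. Sort them by the $2^{j-2}$-cube containing the source. The average of $f_j^h$ on that cube is at most $2^d$, so Lemma~\ref{fine} applies after rescaling. Each point is reached from $O(1)$ of these cubes. Hence the surviving pairs contribute at most $C+C\sup_iK_i*\rho_{\delta2^i}*f$, outside a set of measure $\lesssim L^{-1}\sum_j\|f_j^h\|_1\le\|f\|_1$. Lemma~\ref{coarse} finishes the proof.
\end{proof}

\section{Proof of Lemma \ref{fine}: the fine scales}\label{sfine}

In this section and the next, $X\lessapprox Y$ means $X\lesssim L^CY$, with $C$ independent of $C_0$. Note that $N\le L$, and that $J$ is large when $C_0$ is. It suffices to bound the measure in Lemma~\ref{fine} by $\lessapprox2^{-cJ}F$.

For a $w$-cube $Q$ define a measure on lines by
\[
d\mu_Q(\ell)=|Q|^{-1}\Big(\int_I\chi_Q(\ell(t))\,dt\Big)d\nu(\ell).
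\]
Its mass is the value of $m_w$ on $Q$. The nearly coplanar part of $m_w$ is
\[
m_w^\theta=\sup_{|\bn|=1}\mu_Q\{|\bn\cdot e_v|\le\theta\}\quad\text{on }Q .
\]
The slopes that lead from a given source to $Q$ have measure $O(w^{d-1})$. Therefore
\begin{equation}\label{triv}
\mu_Q\{y\in Y\}\lesssim2^N\sigma(Y).
\end{equation}
In particular we may assume $F\gtrsim2^{-N}$, since otherwise $m_h\le1$.

\begin{lemma}\label{flat}
There are $c_*=c_*(d)>0$ and a dyadic $\theta=\theta(d,N,J)\le2^{-N}$, with $\log(1/\theta)\lesssim J(N/J)^{d-2}$, such that for dyadic $w\in[h,\theta]$,
\[
\|m_w\|_q^q\lessapprox F,\qquad\|m_w^\theta\|_q^q\lessapprox2^{-c_*J}F .
\]
\end{lemma}

\begin{lemma}\label{trans}
There is an integer $A_0=A_0(d)\ge3$ with the following property. Let $\theta\le1/2$, $R$ and $h\le R'=R\theta^{A_0}$ be dyadic. Let $\eta$ be any finite measure on lines that have slope in $\V$ and pass within $CR$ of a point $(t_0,x_0)$. Define $\tilde m_w,\tilde m_w^\theta$ like $m_w,m_w^\theta$, with $\eta$ in place of $\nu$ and $\sech((t-t_0)/R)\,dt$ in place of $\chi_I\,dt$. Then
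\[
\|\tilde m_h\|_q\lesssim\Big(\log\frac Rh\Big)^C\Big(\|\tilde m_{R'}\|_q+\sum_{h\le w\le R'}\|\tilde m_w^\theta\|_q\Big),
\]
where the sum is over dyadic $w$.
\end{lemma}

We now prove Lemma~\ref{fine} from these two lemmas. Set
\[
r=\lceil2^{c_*J/4}\rceil,\quad G=r^{1/(4(d-1))},\quad k_0=\lceil2N/\log_2G\rceil,\quad R_k=\theta^{A_0k},\quad\delta=R_{k_0+1}.
\]
Since $k_0\lesssim N/J$, this $\delta$ has the stated size. Terms of size $O(h^{-C}e^{-c/\theta})$ will be called negligible. They are $O(hF)$, because $1/\theta\ge2^J\ge L^2$.

\medskip\noindent\textbf{Step 1: a range of scales with little growth.}
Let $\mathbb E_k$ denote averaging on the $R_k$-cubes of $\V$. The pairs with $\mathbb E_1\omega_y(v)<2^{-N}$ have mass $O(2^{-N}F)$ and may be discarded. For every other pair there is a first $k\le k_0$ with $\mathbb E_{k+1}\omega_y(v)\le G\,\mathbb E_k\omega_y(v)$, since $\omega_y\le2^N$. Let $\nu_k$ be the part of $\nu$ with this index, and $\omega_{y,k}$ its density. The condition defining $\nu_k$ depends only on the $R_{k+1}$-cube of $v$, so
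\begin{equation}\label{quiet}
\mathbb E_{k+1}\omega_{y,k}\le G\,\mathbb E_k\omega_y .
\end{equation}
Fix $k$ and write $R=R_k$, $R'=R_{k+1}$.

\medskip\noindent\textbf{Step 2: partition of the slopes.}
Let $B$ be an $R$-cube in $\{1\le t<3\}$, with central time $t_B$. A packet consists of one source and one $R$-cube of slopes. Let $\nu^B$ and $\nu_k^B$ be the restrictions of $\nu$ and $\nu_k$ to the packets containing a line that meets $B$. Put
\[
M_B=R^{1-d}\|\nu^B\|,\qquad M_B^\theta=R^{1-d}\sup_{\bn}\nu^B\{|\bn\cdot e_v|\le\theta\}.
\]
All lines of $\nu^B$ pass within $CR$ of $B$. Hence
\begin{equation}\label{MB}
\sum_BM_B^q|B|\lesssim\|m_R\|_q^q,\qquad\sum_B(M_B^\theta)^q|B|\lesssim\|m_R^\theta\|_q^q .
\end{equation}

Place points in each $R$-cube of slopes, their number being comparable to a large fixed multiple of its $\nu^B$-mass. Partition the points by Lemma~\ref{Mat} into at most $r$ classes, contained in simplices $S_a$. On each cube let $\pi_a$ be the fraction of its points that lie in class $a$. Then $\|\pi_a\nu^B\|\approx\|\nu^B\|/r$, and $\pi_a$ is supported in $S_a+[-R,R]^{d-1}$.

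Apply Lemma~\ref{trans} to $\eta_a=\pi_a\nu_k^B$, with the weight $\zeta_B=\sech((t-t_B)/R)$, and call the resulting densities $\tilde m_{a,w}$. Times outside $I$ give negligible terms, which we omit. The slopes leading from one source to an $R'$-cube lie in $O(1)$ cubes of side $R'$. So \eqref{quiet} gives
\[
\tilde m_{a,R'}\lesssim GR^{1-d}\|\pi_a\nu^B\|\lesssim GM_B/r .
\]
Also $\sum_a\int\tilde m_{a,R'}\lesssim M_B|B|$. Put $u_a=b_{dh}*\iint\delta_{\ell(t)}\zeta_B\,dt\,d\eta_a$. Since $\|u_a\|_q\lesssim\|\tilde m_{a,h}\|_q$, we obtain
\begin{equation}\label{cells}
\sum_a\|u_a\|_q^q\lessapprox(G/r)^{q-1}M_B^q|B|+\sum_a\sum_w\|\tilde m^\theta_{a,w}\|_q^q .
\end{equation}
Here $\tilde m^\theta_{a,w}\lesssim\zeta_Bm_w^\theta$, and at time $t$ it is supported within $C(R+|t-t_B|)$ of $B$. By Lemma~\ref{flat}, the last term of \eqref{cells}, summed over $B$, is thus $\lessapprox r2^{-c_*J}F$.

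\medskip\noindent\textbf{Step 3: orthogonality.}
Let $P_a$ be the Fourier projection onto
\[
\Gamma_a=\{\xi:\xi\cdot e_v=0\text{ for some }v\in S_a+[-2\theta^2,2\theta^2]^{d-1}\}.
\]
The complement of $\Gamma_a$ consists of two cones, each an intersection of $O(1)$ half-spaces. Thus $P_a$ is bounded on every $L^s$, $1<s<\infty$, uniformly in $a$. Let $\varphi$ be a Schwartz function with $\hat\varphi=1$ on the unit ball, and put $u_a'=u_a-\varphi_\delta*u_a$, where $\varphi_\delta=\delta^{-d}\varphi(\cdot/\delta)$.

For $\xi\notin\Gamma_a$ the slopes of $\eta_a$ satisfy $|\xi\cdot e_v|\gtrsim\theta^2|\xi|$. The Fourier transform of $\sech$ decays exponentially, so $|\hat u_a(\xi)|\lesssim e^{-cR\theta^2|\xi|}$ there. As $R\theta^2/\delta\ge1/\theta$, the function $u_a'-P_au_a'$ is negligible in $L^2$. On $B$ we therefore have, up to negligible terms,
\begin{equation}\label{split}
m_h[\nu_k]\lesssim\sum_au_a\lesssim\rho_\delta*\mm[\nu_k]+\Big|\sum_aP_au_a'\Big|.
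\end{equation}

Suppose first that $M_B\ge rM_B^\theta$. If $0\ne\xi\in\Gamma_a$, then $S_a$ meets the slab $\{|\xi\cdot e_v|\le2d\theta^2|\xi|\}$. So it either lies in the doubled slab or is crossed by one of its two boundary hyperplanes. The first alternative holds for $O(rM_B^\theta/M_B)=O(1)$ simplices, and the second for $O(r^{1-1/(d-1)})$. Consequently the map $(g_a)\mapsto\sum P_ag_a$ has norm $O(r^{1/2-1/(2(d-1))})$ from $\ell^2L^2$ to $L^2$. It has norm $O_s(r^{1-1/s})$ from $\ell^sL^s$ to $L^s$. Interpolating with $s$ close to one gives
\[
\Big\|\sum_aP_au_a'\Big\|_q^q\lesssim(r/G^2)^{q-1}\sum_a\|u_a\|_q^q .
\]
If $M_B<rM_B^\theta$, use the trivial factor $r^{q-1}$ instead. Combining the two cases with \eqref{MB}, \eqref{cells} and Lemma~\ref{flat},
\[
\sum_B\Big\|\sum_aP_au_a'\Big\|_q^q\lessapprox(G^{1-q}+r^22^{-c_*J})F\lesssim2^{-cJ}F .
\]
Sum \eqref{split} over the $O(L)$ values of $k$ and apply Chebyshev's inequality. This proves Lemma~\ref{fine}. \qed

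\section{Proof of Lemma \ref{flat}: sources near affine subspaces}\label{sflat}

Fix $w$ and write $m=m_w$. Sets called $E$ are finite unions of $w$-cubes with times in $I$. We let $E^*$ be the union of the triples of those cubes, and put $T_\ell(E)=\{t\in I:\ell(t)\in E\}$.

\subsection{Two consequences of Lemma \ref{nik}}
Let $H_\lambda(E)$ be the union of the $w$-cubes that meet a segment, with slope in $\V$ and times in $I$, on which $E$ has density at least $\lambda$. Each of its points is within $Cw$ of $E$, or lies on a segment of length at least $w$ on which $E^*$ has density at least $\lambda$. Integrating Lemma~\ref{nik} in $t_0$ gives
\begin{equation}\label{halo}
|H_\lambda(E)|\lessapprox\lambda^{-d}|E| .
\end{equation}

Next let $P$ be a hyperplane with unit normal $\bn$, and let $\varsigma\ge h$. We claim that
\begin{equation}\label{room}
\nu\big\{\operatorname{dist}(y,P)\le\varsigma,\ |\bn\cdot e_v|\ge2^J\varsigma,\ |T_\ell(E)|\ge\lambda\big\}\lessapprox2^{-J}\lambda^{-d}|E| .
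\end{equation}
It suffices to treat one of the $O(L)$ classes $\beta\le|\bn\cdot e_v|<2\beta$ with $\beta\ge2^J\varsigma$. Let $U$ be the union of the $h$-cubes meeting the segments $y+[0,2^{-J}]e_v$ of this class. Take as new time $t'$ the signed distance to $P$ divided by $\beta$, and as new space variable the projection to $P$. In these coordinates the slopes are bounded, $U$ lies in $\{|t'|\lesssim2^{-J}\}$, and $E^*$ is covered by $h$-cubes of comparable total volume. Every point of $U$ lies on a line that spends time at least $\lambda$ in $E^*\cap\{1/8\le|t'|\le9\}$. Lemma~\ref{nik}, applied on each slice of $U$, gives $|U|\lessapprox2^{-J}\lambda^{-d}|E|$. Now \eqref{KT} proves \eqref{room}.

For $P=\{t=t_0\}$ and $\varsigma=2^{-J}$ the condition on $v$ is void. Summing over $O(2^J)$ such hyperplanes and integrating in $\lambda$, we get
\begin{equation}\label{weak}
\int_Em\lessapprox(|E|/F)^{1/d}F,\qquad\text{and hence}\qquad\int_Em^q\lessapprox(|E|/F)^{1-q/p}F .
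\end{equation}
Together with $\int m\lesssim F$ this gives $\|m\|_q^q\lessapprox F$. If $m^Y$ is the part of $m$ with sources in a $2^{-J}$-cube $Y$, one hyperplane suffices, and the same argument gives
\begin{equation}\label{point}
\|m^Y\|_q^q\lessapprox2^{-J(q-1)}\sigma(Y).
\end{equation}

\subsection{Induction on the dimension}
For $0\le k\le d-2$ we shall choose dyadic $\theta_k\le2^{-J}$ with $\log(1/\theta_k)\lesssim J(N/J)^k$, and $c_k\in(0,1]$, such that
\begin{equation}\label{ind}
\|m^{(k)}\|_q^q\lessapprox2^{-c_kJ}F,\qquad\text{where }m^{(k)}=\sup_P\mu_Q\{\operatorname{dist}(y,P)\le\theta_k\}\text{ on }Q .
\end{equation}
The supremum is over affine subspaces of dimension $k$, called $k$-flats. For $k=0$ take $\theta_0=2^{-J}$ and sum \eqref{point}.

Assume \eqref{ind} for $k-1$. Put $\varepsilon=2^{-c_{k-1}J}$ and define $\tau$ by $\tau^{3d+4}=\varepsilon^{1/(4d)}$. The set $Z=\{m^{(k-1)}>\varepsilon^{1/2}\}$ satisfies $|Z|\lessapprox\varepsilon^{1/4}F$. By \eqref{weak} and $\int m\lesssim F$, it suffices to prove
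\begin{equation}\label{goal}
|E|\lessapprox\tau F,\qquad E=\{m^{(k)}>\tau\}\setminus Z .
\end{equation}
For each $w$-cube $Q\subset E$ choose a flat $P_Q$ witnessing $m^{(k)}>\tau$. We identify a flat $P$ with the orthogonal projection onto the span $\hat P$ of $\{1\}\times P$ in $\R^{d+1}$, and so with a point of a Euclidean space.

\medskip\noindent\textbf{Step 1: a finite list of flats.}
Choose sources $y_0,\dots,y_k$ within $\theta_k$ of $P_Q$, each farther than $\theta_{k-1}$ from the affine span of its predecessors. Since $Q\not\subset Z$, the admissible sources have $\mu_Q$-measure at least $\tau/2$ at each choice. By \eqref{triv}, these tuples have $\sigma^{k+1}$-measure at least $2^{-CN}$. Each tuple determines $P_Q$ up to $C\theta_k\theta_{k-1}^{-k}$. Hence all the $P_Q$ lie within $C\theta_k\theta_{k-1}^{-k}$ of a list of at most $2^{C_1N}$ flats, where $C_1=C_1(d)$ is an integer.

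\medskip\noindent\textbf{Step 2: separation.}
Set
\[
\varsigma_i=2^{-(C_1+4)N}\theta_{k-1}^{2i},\qquad i_0=\lceil C_1N/\log_2(1/\tau)\rceil+1,\qquad\theta_k=\varsigma_{i_0}\theta_{k-1}^k .
\]
Then $\theta_k$ has the required size. For each member of the list there is $i<i_0$ such that its $\varsigma_{i+1}$-cube contains at least a fraction $\tau$ of the members in its $\varsigma_i$-cube. A $\varsigma_i$-cube has at most $1/\tau$ such subcubes, which we number. Sort the members by $i$, by this number, and by the position of the $\varsigma_i$-cube modulo two. Keep one flat from each subcube.

This splits $E$ into $\lessapprox1/\tau$ classes. Each class is a disjoint union of sets $E_P$, indexed by $\varsigma_i$-separated flats $P$. If $Y_P$ is the set of sources within $C\varsigma_{i+1}$ of $P$, then
\begin{equation}\label{heavy}
\mu_Q\{y\in Y_P\}>\tau\quad\text{for }Q\subset E_P .
\end{equation}
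For $P\ne P'$ there is a unit vector orthogonal to $\hat P'$ whose projection $u$ to $\hat P$ has length $\gtrsim\varsigma_i$. If $y\in Y_P\cap Y_{P'}$, then $(1,y)$ lies within $C\varsigma_{i+1}/\varsigma_i=C\theta_{k-1}^2$ of $\hat P\cap u^\perp$. Thus $Y_P\cap Y_{P'}$ lies within $\theta_{k-1}$ of a $(k-1)$-flat.

\medskip\noindent\textbf{Step 3: a line rarely changes its flat.}
Fix a class. Put $\lambda=\tau^3$, $H_P=H_\lambda(E_P)$ and $n=\sum_P\chi_{H_P}$. Since $\sum|E_P|\lesssim F/\tau$, \eqref{halo} gives $\int n\lessapprox\tau^{-3d-1}F$.

Let $D_\ell$ be the set of times $t$ for which there are $P\ne P'$ with $y\in Y_P\cap Y_{P'}$ and $\ell(t)\in H_P\cap H_{P'}$. Put $Z'=Z\cup\{n>\varepsilon^{-1/4}\}$. By Step 2 and \eqref{weak},
\begin{equation}\label{double}
\int|D_\ell|\,d\nu\le\int_{Z'}m+\varepsilon^{1/2}\int_{(Z')^c}n^2\lessapprox\varepsilon^{1/(4d)}\tau^{-3d-1}F=\tau^3F .
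\end{equation}

Fix a line $\ell$, and consider the $P$ with $y\in Y_P$ and $|T_\ell(E_P)|<\lambda$. By repeated bisection of $I$, cover each $T_\ell(E_P)$ with disjoint intervals on which its density lies in $[\lambda,2\lambda]$. On these intervals $\ell(t)\in H_P$, so intervals belonging to different $P$ overlap only inside $D_\ell$. The intervals in which $D_\ell$ has density at most $1/2$ therefore have total length at most $2|I|$. The union of the others has measure at most $2|D_\ell|$. As the sets $T_\ell(E_P)$ are disjoint, their total measure is $\lesssim\lambda+|D_\ell|$.

For the pairs $(\ell,P)$ with $y\in Y_P$ and $|T_\ell(E_P)|\ge\lambda$, use \eqref{room} with $\varsigma=\varsigma_0$ and a hyperplane containing $P$. For each $P$ the excluded slopes carry mass $\lesssim2^{N+J}\varsigma_0F$, and the sum of these masses is $\lesssim2^{-2N}F$. By \eqref{heavy} and \eqref{double},
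\begin{align*}
\tau\sum_P|E_P|&\le\int\sum_P\chi_{Y_P}(y)|T_\ell(E_P)|\,d\nu\\
&\lessapprox\big(\tau^3+2^{-J}\tau^{-3d-1}+2^{-2N}\big)F\lesssim\tau^3F .
\end{align*}
Summing over the classes proves \eqref{goal}, and hence \eqref{ind}.

\subsection{Hyperplanes}
Define $\tau$ and $Z$ as above with $k=d-1$, and put $\theta=2^{-(C_1+4)N}\theta_{d-2}^{d-1}$. Suppose $w\le\theta$, $Q\not\subset Z$ and $m_w^\theta>\tau$ on $Q$. The sources concerned lie within $C\theta$ of a hyperplane through $Q$. By Step 1, $Q$ then lies within $C2^{-(C_1+4)N}$ of one of $2^{C_1N}$ fixed hyperplanes. These cubes lie in a bounded region, so their total measure is $\lesssim2^{-4N}\lesssim\tau F$. Now \eqref{weak} gives the bound for $m_w^\theta$, and Lemma~\ref{flat} is proved. \qed

\section{Proofs of Lemmas \ref{nik} and \ref{trans}}\label{spot}

\subsection{Plurisubharmonic functions}
Let $\mathbb X=(\operatorname{Im}\HH)^d\cong\R^{3d}$, with units $(\bi_1,\bi_2,\bi_3)=(\bi,\mathbf j,\mathbf k)$. Write $X=\bi z+X''$, where $z\in\R^d$ and $X''\in\mathbf j\R^d+\mathbf k\R^d$. For a real function $\psi$ define the quaternionic Hermitian matrix
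\[
(H\psi)_{jk}=\sum_{a,b=1}^3\bi_a\bar\bi_b\,\partial_{ja}\partial_{kb}\psi .
\]
Call a continuous $\psi$ plurisubharmonic (psh) if $H\psi\ge0$ in the sense of distributions. The symbol of $H$ at $\xi\in\mathbb X$ is $-\xi\xi^*$. So for each $a\in\HH^d$, the operator $a^*Ha$ is a sum of squares of constant vector fields. Consequently $D^2\psi\ge0$ implies $H\psi\ge0$, and maxima of psh functions are psh. For real $e\in\R^d$, $e^TH\psi\,e$ is the Laplacian of $\tau\mapsto\psi(X+\tau e)$ on $\operatorname{Im}\HH=\R^3$. Thus psh functions are subharmonic on these three-dimensional planes. We also have
\begin{equation}\label{chain}
H(\Theta\circ\psi)=\Theta'(\psi)H\psi+\Theta''(\psi)\nabla\psi(\nabla\psi)^*,\qquad\nabla\psi\in\mathbb X .
\end{equation}

Let $\det$ be the Moore determinant and $\mathsf D$ its polarization. If the matrix $\Xi$ has columns $\xi_1,\dots,\xi_d$, Lemma~\ref{Moore} gives
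\[
d!\,\mathsf D(\xi_1\xi_1^*,\dots,\xi_d\xi_d^*)=\det(\Xi\Xi^*).
\]
Hence $\mathsf D$ is nonnegative on nonnegative matrices. The right side is unchanged when $\xi_1$ is replaced by $-\xi_1-\dots-\xi_d$. Taking Fourier transforms, we recover Alesker's identity \cite{Al}
\begin{equation}\label{sym}
\int u_0\,\mathsf D(Hu_1,Hu_2,\dots,Hu_d)=\int u_1\,\mathsf D(Hu_0,Hu_2,\dots,Hu_d)
\end{equation}
for test functions. By cutoff and mollification it holds for $C^{1,1}$ functions when $u_0$ has compact support.

Let $T$ be large and $\Lambda=\log T$. Fix a smooth $0\le\chi\le1$ that equals one on $\{|z|\le3d,\ |X''|\le1/4\}$ and is supported in $\{|z|\le4d,\ |X''|\le1/2\}$. Put $\varrho^2=|X''|^2+T^{-2}$ and $\phi=\chi\log\varrho^2$, so $-2\Lambda\le\phi\le0$. By \eqref{chain},
\[
H\log\varrho^2=4\varrho^{-2}\big(\mathrm{Id}-\varrho^{-2}X''X''^*\big),\qquad H\phi=\chi H\log\varrho^2+O(\varrho^{-1}).
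\]
Therefore $|\det H\phi|\lesssim T^{-2}\varrho^{-2d-2}+\varrho^{1-2d}$. Since $X''$ ranges over $\R^{2d}$,
\begin{equation}\label{mass}
\int|\det H\phi|\lesssim1\quad\text{uniformly in }T .
\end{equation}
For a unit cube $Q\subset\R^d$, let $\phi_Q$ be $\phi$ translated to the center of $\bi Q$.

\begin{lemma}\label{env}
Given finitely many numbers $g_Q\ge0$, there is a psh $\psi\in C^{1,1}$ such that $u=-\psi$ tends to zero at infinity, $-g_Q\phi_Q\le u\le2\Lambda\max g_Q$, and almost everywhere
\[
u^a\det H\psi\le(2\Lambda)^a\sum_Qg_Q^{d+a}|\det H\phi_Q|,\qquad a=0,1 .
\]
\end{lemma}

\begin{proof}
We use the envelope argument of \cite{BT}. Let $\psi$ be the supremum of the psh functions below $\Phi=\min_Qg_Q\phi_Q$. The constant $-2\Lambda\max g_Q$ is a competitor. So is a large multiple of $-(1+|X|^2)^{-1/2}$, whose Hessian is $3(1+|X|^2)^{-5/2}((1+|X|^2)\mathrm{Id}-XX^*)$. This gives the bounds on $u$.

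The obstacle $\Phi$ is Lipschitz and semiconcave. The psh class is preserved by translations, averages and addition of constants, so $\psi$ has both properties too. By Dini's theorem it is a locally uniform limit of competitors, hence psh. Being semiconcave and subharmonic, it is $C^{1,1}$.

Consider a point $X_0$ where $\psi$ is twice differentiable. If $\psi(X_0)<\Phi(X_0)$, then $\det H\psi(X_0)=0$. Otherwise, take the second-order Taylor polynomial of $\psi$ and add $\epsilon(r^2/2-|X-X_0|^2)$, with $\epsilon$ and then $r$ small. This is psh, lies below $\Phi$ on $|X-X_0|\le r$, and lies below $\psi$ on the boundary. Its maximum with $\psi$ would give a larger competitor. If instead $\psi(X_0)=g_Q\phi_Q(X_0)$, then $0\le H\psi\le g_QH\phi_Q$ and $u\le2\Lambda g_Q$ at $X_0$.
\end{proof}

Let $G\ge0$ be smooth with $-G$ psh. Let $\Theta$ be smooth, convex, nondecreasing and zero near the origin. Then $\Theta(u)$ has compact support, and $H\Theta(u)\ge-\Theta'(u)H\psi$. Apply \eqref{sym} and let $\Theta(u)$ increase to $u^k$ with $\Theta'(u)\le ku^{k-1}$. As in \cite{Bl}, we obtain for $k\ge1$
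\[
\int u^k\,\mathsf D(-HG,\dots)\le k\int Gu^{k-1}\,\mathsf D(H\psi,\dots),
\]
where the dots stand for Hessians of psh $C^{1,1}$ functions. Now let $G_i(X_i)$ be the Newtonian potential of a smooth integrable density $\varpi_i(X_i)\ge0$. The only nonzero entry of $-HG_i$ is $4\pi\varpi_i$, in position $(i,i)$. Iterating the last inequality gives
\begin{align}
\int u^{d+a}\prod_{i=1}^d\varpi_i&\lesssim\prod_{i\ge2}\|G_i\|_\infty\int G_1u^a\det H\psi\qquad(a=0,1),\label{sl1}\\
\int u^d\,\Delta_{X_1}\psi\prod_{i\ge2}\varpi_i&\lesssim\prod_{i\ge2}\|G_i\|_\infty\int u\det H\psi .\label{sl2}
\end{align}

\subsection{Proof of Lemma \ref{nik}}
Rescale so that the cubes have side one and $t_0=0$, and put $T=1/h$. The cubes with $|t|\le10d$ satisfy the estimate trivially, so we discard them. The case of bounded $T$ is also trivial. We may restrict $x$ to a cube of side $T$, because it sees only the part of $E$ within distance $C_AT$.

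Apply Lemma~\ref{env} with $g_Q=1$ for $Q\subset E$. Then $u\ge\Lambda$ within distance $C_A/T$ of $\bi E$. Fix $x$, $v$ and a point $X$ within $d/T$ of $\bi(0,x)$. Let $S=\{t:(t,x+tv)\in E\}$. The function
\[
U(\tau)=\int_S\min(T,|\tau-\bi t|^{-1})\,dt
\]
on $\R^3$ is $O_A(\Lambda)$, tends to zero at infinity, and is harmonic outside the $1/T$-neighborhood of $\bi S$. The function $u(X+\tau e_v)$ is nonnegative and superharmonic, and is at least $\Lambda$ on that neighborhood. By the maximum principle,
\[
u(X)\gtrsim_AU(0)\ge\int_S\frac{dt}{|t|+1}.
\]
Let $\varpi_1$ be a smooth radial probability density supported in $|X_1|\le1/T$. For $i\ge2$, let $\varpi_i$ be its convolution with length measure on the corresponding side of the $x$-cube. Then $G_i\lesssim\Lambda$ for $i\ge2$, and $G_1\le|X_1|^{-1}$. The estimate now follows from \eqref{sl1} with $a=0$, Lemma~\ref{env} and \eqref{mass}. \qed

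\subsection{A concavity lemma}
Below, $\mathsf g$ is a standard Gaussian vector in $\R^3$ or in $\mathbb X$, and $\mathbf E$ is expectation.

\begin{lemma}\label{conc}
Let $U$ be a bounded Newtonian potential of a positive measure on $\R^3$. Let $k>0$ be integrable on $\R$, with $\log k$ $1$-Lipschitz. Put $\mathcal I(s)=\int k(t)\,\mathbf EU(\bi t+e^{-s}\mathsf g)\,dt$. For $s\ge1$ and $0\le\kappa\le1/2$,
\[
\mathcal I((1-\kappa)s)\ge(1-C/s)\big((1-\kappa)\mathcal I(s)+\kappa\mathcal I(0)\big).
\]
\end{lemma}

\begin{proof}
By linearity take $U=|\cdot-\bi t_0-\tau''|^{-1}$. Its Gaussian mean at distance $r$ from the pole is $r^{-1}\operatorname{erf}(e^sr/\sqrt2)$. If $|\tau''|\ge e^{-s/4}$, then $\mathcal I((1-\kappa)s)\ge(1-C/s)\sup\mathcal I$. Otherwise, for all $s'\ge0$,
\[
\mathcal I(s')-\mathcal I(0)=k(t_0)\big(2\min(s',\log(1/|\tau''|))+O(1)\big).
\]
The minimum is concave in $s'$. The error is absorbed because $\mathcal I((1-\kappa)s)\ge k(t_0)(s/2-C)$.
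\end{proof}

The lemma applies to each function $\tau\mapsto u(X+\tau e)$ with $e\ne0$ real, since it is superharmonic and tends to zero.

\subsection{Proof of Lemma \ref{trans}}
We drop the tildes on $m$. It suffices to find $\epsilon=\epsilon(d)>0$ and $A_0$ such that
\begin{equation}\label{step}
\|m_w\|_q\lesssim\|m_{w'}\|_q+\|m_w^\theta\|_q\quad\text{whenever }T=R/w\ge\theta^{-A_0},
\end{equation}
where $w'$ is the least dyadic number above $wT^\epsilon$. Indeed, starting from $h$, we pass $R'$ after $O(\log\log(R/h))$ steps, and $\|m_w\|_q$ decreases in $w$.

Normalize $w=1$ and $(t_0,x_0)=0$, and put $\zeta=\sech(t/T)$. The part of the measure outside $\mathcal B=[-T^2,T^2)^d$ has mass $O(e^{-cT}\|m_{w'}\|_q)$, and we omit it in the upper bounds below. Choose $g\ge0$, supported in $\mathcal B$ and constant on unit cubes, with $\|g\|_{d+1}=1$ and $\int gm_1=\|m_1\|_{L^q(\mathcal B)}$. Lemma~\ref{env} gives $u\le2\Lambda$ with $\int u\det H\psi\lesssim\Lambda$.

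Let $0<\epsilon<\kappa$ be small, and let $k$ be the probability density on $\R^d$ proportional to $e^{-\kappa^2|z|}$. For a real matrix $\Sigma\ge0$ define
\[
W(z,\Sigma)=\mathbf E\,u(\bi z+\Sigma^{1/2}\mathsf g),\qquad\tW=k*W,\qquad
\Psi(s)=\iint\tW(\ell(t),e^{-2s})\,\zeta\,dt\,d\eta .
\]
Scalars here stand for multiples of the identity. By superharmonicity, $W$ decreases as $\Sigma$ increases. The function $\tW$ varies by a factor $1+O(\kappa^2)$ on unit cubes. Since $u\ge-g_Q\phi_Q$,
\begin{equation}\label{low}
\Psi(\kappa\Lambda)\gtrsim_\kappa\Lambda\|m_1\|_{L^q(\mathcal B)} .
\end{equation}

\medskip\noindent\textbf{Step 1: an upper bound for $\Psi(\epsilon\Lambda)$.}
Let $\varpi_i$ be length measure on an interval of length $2T^2$ in $\bi\R$, convolved with a Gaussian of variance at least $T^{-2}$. Then $G_i\lesssim\Lambda$. By Jensen's inequality and \eqref{sl1}, on every translate of $\mathcal B$,
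\begin{equation}\label{Wp}
\|W(\cdot,\varkappa)\|_{d+1}\lesssim\Lambda\qquad(\varkappa\ge T^{-2}).
\end{equation}
We claim that, on the same sets,
\begin{equation}\label{Wdiff}
\|W(\cdot,T^{-2\epsilon})-W(\cdot,T^{2\epsilon})\|_{d+1}\lesssim\epsilon^{1/(d+1)}\Lambda .
\end{equation}
Change the variance in one coordinate at a time, say in $X_1$. With the other variables fixed, $u$ is the potential of $\mu=\Delta_{X_1}\psi/4\pi$. The difference of its two Gaussian means is $\mathcal K*\mu$, where $0\le\mathcal K\le|\cdot|^{-1}$ and $\mathcal K$ has integral $O(\epsilon\Lambda)$ on every line. Expand $(\mathcal K*\mu)^{d+1}(\tau)$ as a multiple integral, and let $\tau_0$ be the integration variable nearest to $\tau$. The others satisfy $\mathcal K(\tau-\tau_i)\le2/|\tau_0-\tau_i|$. Thus $(\mathcal K*\mu)^{d+1}\lesssim\mathcal K*(u^d\mu)$, and
\[
\int(\mathcal K*\mu)^{d+1}(\bi t)\,dt\lesssim\epsilon\Lambda\int u^d\,d\mu .
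\]
Jensen's inequality in the other variables and \eqref{sl2} now give \eqref{Wdiff}.

Both estimates pass to $\tW$. Comparison of Gaussian densities gives $\tW(z,T^{2\epsilon})\lesssim\tW(z',2T^{2\epsilon})$ for $z,z'$ in one $w'$-cube. H\"older's inequality therefore yields
\begin{equation}\label{up}
\Psi(\epsilon\Lambda)\lesssim\Lambda\big(\epsilon^{1/(d+1)}\|m_1\|_q+\|m_{w'}\|_q\big).
\end{equation}

\medskip\noindent\textbf{Step 2: one line, and $d$ transversal lines.}
Let $\epsilon\Lambda\le s\le\kappa\Lambda$, and take $A_0$ large in terms of $\epsilon$ and $\kappa$. Put $\Sigma_v=e_ve_v^T+e^{-2(s+d)}$. Apply Lemma~\ref{conc} along a line $\ell$ of slope $v$, rescaled by $T$, with weight $\sech$ and depths $\Lambda$ and $\Lambda+s+d$. Dropping the term $\mathcal I(0)$ and using monotonicity in $\Sigma$, we get
\begin{equation}\label{line}
\int\tW(\ell(t),\Sigma_v)\,\zeta\,dt\ge(1-2\kappa)\int\tW(\ell(t),e^{-2s})\,\zeta\,dt .
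\end{equation}

Call $(v_1,\dots,v_d)$ transversal if $\sum e_{v_i}e_{v_i}^T\ge(\theta/d)^2$. For such a tuple consider $\tW(z,\sum e^{-2s_i}e_{v_i}e_{v_i}^T)$. Apply Lemma~\ref{conc} in each $s_i$ in turn, with the weight supplied by $k$, to compare $s_i=(1-\kappa)(s+2d)$ with $s_i\in\{0,s+2d\}$. Keep only the terms in which at most one $s_i$ is zero. Since $\kappa s/2\ge\log(d/\theta)+2d$, monotonicity in $\Sigma$ gives
\begin{multline}\label{joint}
\tW(z,e^{-2(1-\kappa/2)s})\\
\ge(1-\kappa^2)\Big((1-\kappa)^d\,\tW(z,e^{-2s})+\kappa(1-\kappa)^{d-1}\sum_{i=1}^d\tW(z,\Sigma_{v_i})\Big).
\end{multline}

\medskip\noindent\textbf{Step 3: iteration.}
For each unit cube $Q$, regard $\mu_Q$ as a measure on slopes. Choose a measure $\pi_Q$ of maximal mass on transversal tuples such that the sum of its $d$ marginals is at most $\mu_Q$. The support of the remainder contains no strictly transversal tuple. If its vectors $e_v$ span $\R^d$, take a tuple of maximal absolute determinant. Every other $e_v$ is a combination of this tuple with coefficients at most one in absolute value. In either case the support lies in a set $\{|\bn\cdot e_v|\le\theta\}$. So the remainder has mass at most $m_1^\theta$.

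Multiply \eqref{joint} by $d$, integrate against $\pi_Q$, and sum over $Q$. By \eqref{Wp}, restoring the remainders costs $O(\Lambda\|m_1^\theta\|_q)$. Then apply \eqref{line}. Because
\[
(1-\kappa)^d+d\kappa(1-\kappa)^{d-1}(1-2\kappa)=1-O(\kappa^2),
\]
the result is
\[
\Psi((1-\kappa/2)s)\ge(1-C\kappa^2)\Psi(s)-C\Lambda\|m_1^\theta\|_q .
\]
The function $\Psi$ is increasing. After $O(\kappa^{-1}\log(1/\epsilon))$ iterations,
\[
\Psi(\kappa\Lambda)\lesssim\epsilon^{-C\kappa}\Psi(\epsilon\Lambda)+C_{\kappa,\epsilon}\Lambda\|m_1^\theta\|_q .
\]
Fix $\kappa$ with $C\kappa<1/(2d+2)$, and insert \eqref{low} and \eqref{up}. For $\epsilon$ small enough the term containing $\|m_1\|_q$ on the right is absorbed. This proves \eqref{step}, and completes the proof of Theorem~\ref{main}. \qed

\appendix
\section{Quoted results}\label{app}

\begin{lemma}[Christ and Rubio de Francia \cite{CR}]\label{CRlem}
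If $N\ge1$, $0\le\omega\le2^N$ and $\int\omega\le1$, then $\|\sup_jK_j^\omega*|f|\|_{1,\infty}\lesssim N\|f\|_1$.
\end{lemma}

\begin{lemma}[Stein and Weiss \cite{SW}, Kalton \cite{Ka}]\label{SW}
For measurable functions $F_m$,
\[
\Big\|\sum_{m\ge1}F_m\Big\|_{1,\infty}\lesssim\sum_{m\ge1}\log(m+1)\|F_m\|_{1,\infty}.
\]
\end{lemma}

\begin{lemma}[Matou\v sek \cite{Ma}]\label{Mat}
Let $k\ge2$ and $2\le r\le n/2$. Any $n$ points of $\R^k$ can be partitioned into at most $r$ classes of size comparable to $n/r$, each contained in a simplex, so that every hyperplane crosses $O_k(r^{1-1/k})$ of the simplices. A hyperplane crosses a simplex if it meets it without containing it.
\end{lemma}

\begin{lemma}[Moore determinant, see \cite{Al}]\label{Moore}
The product of the eigenvalues of a quaternionic Hermitian $d\times d$ matrix $A$ is a real homogeneous polynomial $\det A$ of degree $d$ in $A$. It satisfies $\det(\Xi A\Xi^*)=\det A\,\det(\Xi\Xi^*)$ for every quaternionic $d\times d$ matrix $\Xi$.
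\end{lemma}

\begin{thebibliography}{99}
\bibitem{Al} S. Alesker, \emph{Non-commutative linear algebra and plurisubharmonic functions of quaternionic variables}, Bull. Sci. Math. 127 (2003).
\bibitem{Ar} B. Arsovski, \emph{The $p$-adic Kakeya conjecture}, J. Amer. Math. Soc. 37 (2024).
\bibitem{BT} E. Bedford and B. A. Taylor, \emph{The Dirichlet problem for a complex Monge--Amp\`ere equation}, Invent. Math. 37 (1976).
\bibitem{Bl} Z. B\l ocki, \emph{Estimates for the complex Monge--Amp\`ere operator}, Bull. Polish Acad. Sci. Math. 41 (1993).
\bibitem{CZ} A. P. Calder\'on and A. Zygmund, \emph{On singular integrals}, Amer. J. Math. 78 (1956).
\bibitem{CJ} Y. Chen and Z. Ji, \emph{Hausdorff--Choquet angular spaces and weak-type $(1,1)$ bounds for rough maximal operators}, arXiv:2609.03785.
\bibitem{CJW} Y. Chen, Z. Ji and X. Wang, \emph{An answer to Stein's open problem on weak $(1,1)$ bounds for rough maximal operators}, arXiv:2612.23352.
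\bibitem{Ch} M. Christ, \emph{Weak type $(1,1)$ bounds for rough operators}, Ann. of Math. 128 (1988).
\bibitem{CR} M. Christ and J. L. Rubio de Francia, \emph{Weak type $(1,1)$ bounds for rough operators II}, Invent. Math. 93 (1988).
\bibitem{Co} A. C\'ordoba, \emph{The Kakeya maximal function and the spherical summation multipliers}, Amer. J. Math. 99 (1977).
\bibitem{DP} F. Di Plinio and I. Parissis, \emph{Maximal directional operators along algebraic varieties}, Amer. J. Math. 143 (2021).
\bibitem{Dv} Z. Dvir, \emph{On the size of Kakeya sets in finite fields}, J. Amer. Math. Soc. 22 (2009).
\bibitem{Fe} R. Fefferman, \emph{A theory of entropy in Fourier analysis}, Adv. Math. 30 (1978).
\bibitem{GK} L. Guth and N. H. Katz, \emph{Algebraic methods in discrete analogs of the Kakeya problem}, Adv. Math. 225 (2010).
\bibitem{Ka} N. J. Kalton, \emph{Convexity, type and the three space problem}, Studia Math. 69 (1981).
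\bibitem{Lai} X. Lai, \emph{Weak $(1,1)$ estimate for maximal truncated rough singular integral operator}, arXiv:2508.17737.
\bibitem{LM} Lai and Mi, \emph{Failure of weak type $(1,1)$ for singular integrals with spherical Hardy space kernels}, arXiv:2612.26358.
\bibitem{LX} X. Lai and L. Xu, \emph{A weak type $(1,1)$ criterion for maximal truncated singular integral operators with rough kernels}, arXiv:2610.15820.
\bibitem{Ma} J. Matou\v sek, \emph{Efficient partition trees}, Discrete Comput. Geom. 8 (1992).
\bibitem{Mix} \emph{Mixed-norm estimates for directional operators and rough singular integrals with variable kernels}, arXiv:2612.46930.
\bibitem{OAI} OpenAI, \emph{The Kakeya maximal conjecture in three dimensions}, preprint, 2026.
\bibitem{Se} A. Seeger, \emph{Singular integral operators with rough convolution kernels}, J. Amer. Math. Soc. 9 (1996).
\bibitem{St} E. M. Stein, \emph{Harmonic Analysis}, Princeton University Press, 1993.
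\bibitem{SW} E. M. Stein and N. J. Weiss, \emph{On the convergence of Poisson integrals}, Trans. Amer. Math. Soc. 140 (1969).
\bibitem{WZ} H. Wang and J. Zahl, \emph{Volume estimates for unions of convex sets, and the Kakeya set conjecture in three dimensions}, arXiv:2502.17655.
\bibitem{ZJ} D. Zheng and J. Jiang, \emph{Weak type $(1,1)$ counterexamples for singular integrals with odd kernels in $H^1\cap L(\log\log L)^\beta$}, arXiv:2612.27935.
\end{thebibliography}

\end{document}
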